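\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Energy-supercritical NLS]{Eventual regularity and almost sure scattering for the 3D energy-supercritical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing nonlinear Schr\"odinger equation
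\[
i\partial_tu+\Delta u=|u|^pu
\]
on $\R^3$ for $4\le p\le 6$. It is energy-supercritical when $p>4$, and $p=6$ is the septic equation. We prove that the weak solutions obtained by truncating the nonlinearity become bounded after a finite time and scatter in $H^1$. This holds for all data of finite mass and energy whose free evolution tends to zero uniformly. It also holds almost surely for suitably randomized data in $H^s$, for any $s\in\R$. We assume no smallness, no symmetry and no a priori bound.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the defocusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
i\partial_tu+\Delta u=|u|^pu,\qquad u(0)=u_0,
\end{equation}
for a complex-valued function $u$ on $\R\times\R^3$. Smooth solutions conserve the mass and the energy
\[
\int_{\R^3}|u|^2\,dx,\qquad \int_{\R^3}\frac12|\nabla u|^2+\frac1{p+2}|u|^{p+2}\,dx.
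\]
The scaling $u\mapsto\lambda^{2/p}u(\lambda^2t,\lambda x)$ preserves the equation and the $\dot H^{s_c}$ norm of the data, where $s_c=\frac32-\frac2p$. The equation is \emph{energy-critical} if $p=4$ and \emph{energy-supercritical} if $p>4$.

We first recall the deterministic theory. For $p=4$, all finite-energy solutions are global and scatter. This is due to Bourgain \cite{Bou99} for radial data and to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} in general. For $p>4$ the conserved quantities control no scale-invariant norm. Global weak solutions can be constructed by compactness \cite{Seg,GV,Caz}, but their uniqueness and regularity are open. Scattering has been proved in various supercritical cases under the hypothesis that a critical norm stays bounded, see for example Killip and Visan \cite{KV} and Bulut \cite{Bul}.

Such a hypothesis can fail. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} constructed blow-up for defocusing supercritical equations in some dimensions $d\ge5$. Tao \cite{Tao18} did so for defocusing systems in every dimension $d\ge3$. A recent preprint \cite{OAI} obtains stable blow-up on $\T^{12}$, and hence blow-up with positive probability for Gaussian data. One is therefore led to ask what happens after a possible singularity. For the Navier--Stokes equations, Leray \cite{Ler} showed that his weak solutions become regular after a finite time. His proof rests on viscosity, which has no counterpart in \eqref{nls}.

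We turn to random data. This theory goes back to Bourgain \cite{Bou96} and to Burq and Tzvetkov \cite{BT}. On Euclidean space, B\'enyi, Oh and Pocovnicu \cite{BOP} obtained local and small-data results for the Wiener randomization. Almost sure scattering for the energy-critical NLS in four dimensions was proved for randomized radial data by Killip, Murphy and Visan \cite{KMV} and by Dodson, L\"uhrmann and Mendelson \cite{DLM}. Spitz \cite{Spi} treated non-radial data with a different randomization.

The closest work to ours is that of Shen, Soffer and Wu \cite{SSW}. They randomized on frequency cubes that shrink at high frequency, and proved almost sure scattering for the energy-critical equation in dimensions three and four, for non-radial data in any $H^s$. All these large-data results use the deterministic energy-critical theorem as a black box, so they do not reach supercritical powers. In the supercritical range, Sy \cite{Sy} constructed invariant measures supported on global solutions on the torus, but these measures are not explicit.

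Here we prove an analogue of Leray's eventual regularity theorem for \eqref{nls} with $4\le p\le6$, together with scattering. We then use it to carry the three-dimensional scattering theorem of \cite{SSW} beyond the energy-critical power.

\subsection{Definition of solutions and of the randomization}
Throughout, $4\le p\le6$. We write $P_{\le N}$ for the usual smooth projection to frequencies $|\xi|\lesssim N$. We call a smooth function $g:(0,\infty)\to(0,\infty)$ \emph{admissible} if
\begin{equation}\label{adm}
g(\rho)=\rho^{p/2}\ \text{ for }\rho\le1,\qquad g\le\rho g'\le\tfrac p2\,g,
\end{equation}
and $g(\rho)/\rho$ is constant for large $\rho$. The equation
\begin{equation}\label{nlsg}
i\partial_tu+\Delta u=F(u):=g(|u|^2)u
\end{equation}
is then cubic at large amplitude, so it is globally well-posed in $H^2$.

\begin{defn}[Leray solutions]\label{def:leray}
Fix any sequence of admissible functions $g_n$ with $g_n(\rho)=\rho^{p/2}$ for $\rho\le n$. Given $u_0\in H^s(\R^3)$ for some $s\in\R$, let $u_n$ solve \eqref{nlsg} with $g=g_n$ and $u_n(0)=P_{\le n}u_0$. A \emph{Leray solution} of \eqref{nls} is a limit of a subsequence of $(u_n)$ in $C_{\rm loc}(\R;L^2_{\rm loc}(\R^3))$.
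\end{defn}

This is the classical construction of weak solutions. If $u_0\in H^2$, then every Leray solution agrees with the strong $H^2$ solution as long as the latter exists, by continuous dependence on the data.

\begin{defn}[Randomization with parameter $a\ge0$]\label{def:rand}
Let $(\psi_j)_{j\in\mathbb N}$ be a smooth nonnegative partition of unity on $\R^3$. Assume that each $\psi_j$ is supported in a cube $Q_j$ whose side length is at most $C\langle\xi\rangle^{-a}$ for all $\xi\in Q_j$, with $C$ independent of $j$. Let $\square_j$ be the Fourier multiplier with symbol $\psi_j$, and let $(\gamma_j)$ be independent standard complex Gaussians on a probability space $\Omega$. We set
\[
f^\omega=\sum_j\gamma_j(\omega)\,\square_jf.
\]
\end{defn}

The standard Wiener randomization has $a=0$. The narrowed randomization of \cite{SSW} satisfies this definition with the same parameter $a$ as in that paper.

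\subsection{Main results}
In the statements below, $K_0$ and $a_0$ are absolute constants. Our first theorem is deterministic.

\begin{thm}[Eventual regularity and scattering]\label{thm:det}
Let $4\le p\le6$ and $u_0\in H^1\cap L^{p+2}(\R^3)$. Suppose that $\|e^{it\Delta}u_0\|_{L^\infty}\to0$ as $|t|\to\infty$. Then Leray solutions exist, belong to $L^\infty(\R;H^1)$, and solve \eqref{nls} in the sense of distributions. Moreover, there is $T_*<\infty$ such that every Leray solution $u$ has the following properties.
\begin{enumerate}
\item On $\{|t|\ge T_*\}$, $u$ is bounded in $(t,x)$ and continuous in $t$ with values in $H^1$.
\item There exist $u_\pm\in H^1$ such that $\|u(t)-e^{it\Delta}u_\pm\|_{H^1}\to0$ as $t\to\pm\infty$.
\end{enumerate}
More precisely, let $K\ge K_0$ and $T_0\ge0$ satisfy
\[
\|u_0\|_{H^1}^2+\|u_0\|_{L^{p+2}}^{p+2}\le K,\qquad \sup_{|t|\ge T_0}\|e^{it\Delta}u_0\|_{L^\infty}\le K^{-4}.
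\]
Then one may take $T_*=T_0+2K^{700}$, and $|u(t,x)|\le K^{-2}$ for $|t|\ge T_*$.
\end{thm}

The hypothesis on the free evolution holds if $u_0\in L^1$, or if $u_0\in H^\sigma$ for some $\sigma>\frac32$. In particular it holds for all Schwartz data. A condition of this kind is natural, since the free evolution of an $H^1$ function can be unbounded at arbitrarily late times. For smooth solutions we obtain an upper bound on the blow-up time which involves no critical norm.

\begin{cor}[No late blow-up]\label{cor:late}
Let $4\le p\le6$ and $u_0\in H^2\cap L^1(\R^3)$, and set
\[
K=K_0+\|u_0\|_{L^1}+\|u_0\|_{H^1}^2+\|u_0\|_{L^{p+2}}^{p+2}.
\]
If the $H^2$ solution of \eqref{nls} exists on $[0,3K^{700}]$, then it exists for all $t\ge0$ and scatters in $H^1$ as $t\to+\infty$.
\end{cor}

Our second theorem allows data of infinite mass and energy.

\begin{thm}[Almost sure scattering]\label{thm:as}
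Let $4\le p\le6$, $s\in\R$ and $f\in H^s(\R^3)$. Suppose that either $a\ge a_0(1+|s|)$, or $s\ge1$ and $a\ge0$. Then for almost every $\omega\in\Omega$ the following holds with $u_0=f^\omega$.

Leray solutions exist, and each of them solves \eqref{nls} in the sense of distributions and satisfies
\[
u-e^{it\Delta}f^\omega\in L^\infty(\R;H^1).
\]
There is $T_*(\omega)<\infty$ such that, on $\{|t|\ge T_*\}$, each Leray solution is bounded and $u-e^{it\Delta}f^\omega$ is continuous in $H^1$. Finally, for each of them there exist $u_\pm\in H^1$ such that
\[
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}f^\omega-e^{it\Delta}u_\pm\|_{H^1}=0.
\]
\end{thm}

To our knowledge, these are the first unconditional results on scattering in the energy space for general large data in the energy-supercritical range. The proofs do not use the energy-critical theorem of \cite{CKSTT}.

We do not rule out singularities before $T_*$, and we do not prove that Leray solutions are unique. After $T_*$, Gronwall's inequality in $L^2$ shows that a Leray solution is determined by its value at $T_*$. The restriction $p\le6$ comes from \eqref{p6} below. We have not tried to optimize the exponent $700$ or the constant $a_0$.

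\subsection{Sketch of the proof}
We estimate solutions of \eqref{nlsg} uniformly in $g$. In this sketch we ignore powers of $K$.

$\bullet$ \textit{Splitting by amplitude.} We write $F=F^\flat+F^\sharp$, where $F^\flat$ is supported where $|u|\le2\ep$ and $F^\sharp$ where $|u|\ge\ep$. In three dimensions, the mass and energy bounds make the Duhamel integral of $F^\flat$ small in $L^\infty$ for all time. It therefore suffices to show that
\[
A(t):=\|F^\sharp(u(t))\|_{L^1}
\]
vanishes for large $t$. The waves emitted by $F^\sharp$ at time $s$ have amplitude at most $(t-s)^{-3/2}A(s)$ at time $t$. This controls the distant past, as in Tao \cite{Tao04}, but not the recent past.

$\bullet$ \textit{A Morawetz estimate from the Monge--Amp\`ere equation.} For a wave $z$ with mass $\cM$, total momentum density $\cP$ and pressure $\Pi\ge0$, we prove
\[
\int_I\int_{\R^3}|z|\,\Pi^{3/4}\,dx\,dt\lesssim|I|^{1/4}\cM^{1/2}\cP^{3/4}.
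\]
The estimate tolerates $L^1$ sources of mass and momentum. Since $\Pi\sim|u|^{p+2}$, its left side controls $\int_IA\,dt$ when $p\le6$.

The idea of testing a conservation law against a solution of the Monge--Amp\`ere equation is that of Serre's compensated integrability \cite{Ser18,Ser19}. Serre's theorem requires a positive stress tensor, and the quantum pressure destroys this positivity. We take the Monge--Amp\`ere density to be $|z|^2$ itself, and the quantum pressure then has a good sign after integration. The third-order computation behind this is of Calabi--Pogorelov type; a similar integrated form appears in Kolesnikov \cite{Kol}.

$\bullet$ \textit{Extinction in finite time.} Suppose that $u=b+z$, where $b$ is uniformly small and $\|z\|_{L^2}\lesssim N^{-1}$. On an interval of length $N^{-11/10}$, the Morawetz estimate gives $\int A\,dt\le N^{-2}$. This is just enough to stop $z$ from gaining mass from $b$. At a well-chosen moment in this interval, everything emitted more than $N^{-17/10}$ earlier is uniformly small and can be added to $b$. What remains satisfies the same hypothesis with $N$ replaced by $2N$. The waiting times are summable, so $z$ disappears in finite time.

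$\bullet$ \textit{Almost conservation.} For rough data we use the high-low decomposition of \cite{Bou98,CO,SSW}, with a small high-frequency forcing term. The extinction result shows that $u$ is large only on a set of times of polynomially bounded measure. This controls the increments of mass and energy for all time.

\subsection{Organization of the paper}
Section \ref{sec:pre} collects notation and known results. Section \ref{sec:str} contains the estimates for the random free evolution, and Section \ref{sec:mor} the Morawetz estimate. The main results are proved in Section \ref{sec:main}.

\section{Preliminary}\label{sec:pre}

\subsection{Notation}
Fix a radial function $\varphi\in C_c^\infty(\R^3;[0,1])$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For $N>0$, $P_{\le N}$ is the multiplier with symbol $\varphi(\xi/N)$. We set $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$. We write $\|\cdot\|_q$ for the norm of $L^q(\R^3)$, and $A:B=\tr(AB)$ for symmetric matrices. Repeated indices are summed.

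Outside Section \ref{sec:str}, the constants implicit in $\lesssim$ are absolute. In particular, they do not depend on $g$, $p$, $K$ or $K_0$. The constant $K_0$ is chosen last, large enough to absorb them.

For admissible $g$, let $G(\rho)=\int_0^\rho g$. By \eqref{adm}, $g(\rho)/\rho$ is nondecreasing and $(\rho g)'\le4g$. Hence
\begin{equation}\label{gG}
g(\rho)\le\rho^{p/2},\qquad 2G(\rho)\le\rho g(\rho)\le4G(\rho).
\end{equation}

\subsection{Useful lemmas}

\begin{lem}[Dispersive and Strichartz estimates, \cite{Caz,KT}]\label{lem:str}
For $t\ne0$,
\[
\|e^{it\Delta}\phi\|_\infty\le|t|^{-3/2}\|\phi\|_1,\qquad \|e^{it\Delta}\phi\|_4\le|t|^{-3/4}\|\phi\|_{4/3}.
\]
If $2\le q\le\infty$ and $\frac2q+\frac3r=\frac32$, then
\[
\Big\|e^{it\Delta}\phi+\int_0^te^{i(t-s)\Delta}h(s)\,ds\Big\|_{L^q_tL^r_x}\lesssim\|\phi\|_2+\|h\|_{L^{10/7}_{t,x}}.
\]
\end{lem}

\begin{lem}[Subcritical theory, \cite{Kat,Caz}]
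If $g$ is admissible and $u(0)\in H^2$, then \eqref{nlsg} has a unique solution $u\in C(\R;H^2)\cap C^1(\R;L^2)$.
\end{lem}

\begin{lem}[Periodic Monge--Amp\`ere equation, \cite{Li}; see also \cite{CL}]\label{lem:MA}
Let $\T$ be a flat torus and $Q$ a constant positive definite matrix. Let $\kappa\in C^\infty(\T)$ be positive, with mean value $\det Q$. Then there is $\phi\in C^\infty(\T)$ such that $Q+\nabla^2\phi$ is positive definite and $\det(Q+\nabla^2\phi)=\kappa$.
\end{lem}

\subsection{Probabilistic theory}
Since $\sum_jc_j\gamma_j$ is Gaussian, for $2\le q<\infty$ we have
\begin{equation}\label{khin}
\Big\|\sum_jc_j\gamma_j\Big\|_{L^q(\Omega)}\le C_q\|c\|_{\ell^2}.
\end{equation}
Also, $\sum_j\psi_j^2\le1$ gives $\sum_j\|\square_jf\|_{H^s}^2\le\|f\|_{H^s}^2$. Thus $f^\omega\in H^s$ almost surely if $f\in H^s$.

\section{Almost sure Strichartz estimates}\label{sec:str}

For functions on $\R\times\R^3$, define
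\[
\|v\|_Y=\sum_{|\alpha|\le2}\Big(\|\partial_x^\alpha v\|_{L^4_{t,x}}+\|\partial_x^\alpha v\|_{L^\infty_tL^4_x}+\|\partial_x^\alpha v\|_{L^\infty_{t,x}}\Big).
\]
The first part of the next lemma is a variant of \cite[Lemma 3.1]{SSW}.

\begin{lem}\label{lem:prob}
Let $f\in H^s(\R^3)$. The following statements hold almost surely.
\begin{enumerate}
\item If $a>4(4-s)$, then $\|e^{it\Delta}P_{>N}f^\omega\|_Y\le C(\omega)N^{4-s-a/4}$ for all $N\in2^{\mathbb N}$.
\item If $s\ge1$, then $f^\omega\in H^1\cap L^\infty$, and $\|e^{it\Delta}f^\omega\|_\infty\to0$ as $|t|\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $N\ge2$ be dyadic and $v_N=e^{it\Delta}P_Nf^\omega$. Let $4\le q<\infty$, and define $r\le q$ by $\frac2q+\frac3r=\frac32$. The Fourier transform of $\square_jP_Nf$ is supported in a cube of side $\lesssim N^{-a}$. Bernstein's inequality from $L^r$ to $L^q$ and Lemma \ref{lem:str} give
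\[
\|e^{it\Delta}\square_jP_Nf\|_{L^q_{t,x}}\lesssim N^{-a(\frac32-\frac5q)}\|\square_jP_Nf\|_2.
\]
By \eqref{khin} and Minkowski's inequality,
\[
\|v_N\|_{L^q(\Omega\times\R\times\R^3)}\lesssim N^{-s-a(\frac32-\frac5q)}\|f\|_{H^s}.
\]
Since $\sum_NN^{-q/10}<\infty$, we have almost surely
\[
\|v_N\|_{L^q_{t,x}}\le C(\omega)N^{\frac1{10}-s-a(\frac32-\frac5q)}\quad\text{for all }N.
\]
The function $v_N$ has time frequencies $O(N^2)$ and space frequencies $O(N)$. Hence
\[
\|v_N\|_{L^\infty_tL^q_x}\lesssim N^{2/q}\|v_N\|_{L^q_{t,x}},\qquad \|v_N\|_{L^\infty_{t,x}}\lesssim N^{5/q}\|v_N\|_{L^q_{t,x}}.
\]
With $q=4$ we get $\|v_N\|_Y\le C(\omega)N^{4-s-a/4}$, and (1) follows by summation.

With $q=10$ and $s\ge1$ we get $\|v_N\|_{L^\infty_{t,x}}\le C(\omega)N^{-2/5}$, which is summable. Each $P_{\le N}f^\omega$ belongs to $H^2$, so its free evolution tends to zero in $L^\infty$, by Lemma \ref{lem:str} and density. This proves (2).
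\end{proof}

\section{A Morawetz estimate}\label{sec:mor}

To a function $z(t,x)$ we associate the densities
\[
\rho=|z|^2,\qquad m=2\im(\bar z\nabla z),\qquad S_{kl}=4\re(\partial_k\bar z\,\partial_lz).
\]

\begin{prop}\label{prop:mor}
Let $I$ be a compact interval and $z\in C(I;H^1(\R^3))$. Let $\Pi\ge0$, $q_0$ and $q=(q_1,q_2,q_3)$ belong to $L^1(I\times\R^3)$. Suppose that, in the sense of distributions,
\begin{equation}\label{laws}
\begin{aligned}
\partial_t\rho+\partial_km_k&=q_0,\\
\partial_tm_k+\partial_l\big(S_{kl}-\partial_k\partial_l\rho+\Pi\delta_{kl}\big)&=q_k.
\end{aligned}
\end{equation}
If $\cM,\cP>0$ satisfy
\[
\|\rho\|_{L^\infty_tL^1_x}+\|q_0\|_{L^1_{t,x}}\le\cM,\qquad \|m\|_{L^\infty_tL^1_x}+\|q\|_{L^1_{t,x}}\le\cP,
\]
then
\[
\int_I\int_{\R^3}|z|\,\Pi^{3/4}\,dx\,dt\le2|I|^{1/4}\cM^{1/2}\cP^{3/4}.
\]
\end{prop}

\begin{proof}
\emph{Step 1. Reduction to a torus.} Let $I=[0,T]$. For $\xi\in\R^3$ and $\lambda,\mu\in\R$,
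\begin{equation}\label{pos}
S_{kl}\xi_k\xi_l+2\lambda\,m\cdot\xi+2\mu\,\nabla\rho\cdot\xi+(\lambda^2+\mu^2)\rho\ge0,
\end{equation}
because the left side equals $|2\xi\cdot\nabla z+(\mu+i\lambda)z|^2$.

Extend $\rho,m,S,\Pi,q_0,q$ by zero outside $I$. Then \eqref{laws} holds on $\R^4$ after we add to $q_0$ and $q$ the boundary terms at $t=0$ and $t=T$. The new sources are measures of total variation at most $2\cM$ and $2\cP$.

Fix $R\ge1$ and $\delta>0$. Convolve all these quantities with a nonnegative smooth approximate identity on $\R^4$ at scale $\delta$. Then sum their translates over the lattice $T\mathbb Z\times(R\mathbb Z)^3$, and finally add the constant $\delta$ to $\rho$. We obtain smooth functions on the corresponding four-dimensional torus $\T$, and we keep the same names for them until Step 5. They satisfy \eqref{laws} and \eqref{pos}, and
\[
\rho>0,\qquad \int_\T\rho\le T(\cM+\delta R^3),\qquad \int_\T|q_0|\le2\cM,\qquad \int_\T|q|\le2\cP.
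\]
Also $\int_\T(\tr S+3\Pi)\le C_z$, with $C_z<\infty$ independent of $\delta$ and $R$. Minimizing \eqref{pos} over $\lambda$ and $\mu$ gives the matrix inequality
\begin{equation}\label{pos2}
S\ge\frac{m\otimes m+\nabla\rho\otimes\nabla\rho}{\rho}.
\end{equation}

\emph{Step 2. The weight.} Greek indices run over $0,\dots,3$, with $\partial_0=\partial_t$, and Latin indices over $1,2,3$. Set
\[
V=\frac{\cP}{\cM},\qquad Q=\operatorname{diag}\Big(\frac VT,\frac1R,\frac1R,\frac1R\Big),\qquad c=\frac V{\int_\T\rho}.
\]
The mean value of $c\rho$ is $\det Q$. By Lemma \ref{lem:MA}, there is $\phi\in C^\infty(\T)$ such that
\[
H:=Q+\nabla^2_{t,x}\phi>0,\qquad \det H=c\rho.
\]
As a function of $t$, $\partial_t\phi$ has period $T$, mean zero, and derivative at least $-V/T$. Therefore $|\partial_t\phi|\le V$. In the same way, $|\partial_k\phi|\le1$.

\emph{Step 3. Upper bound.} Let
\[
\mathbf T=\begin{pmatrix}\rho&m^{\mathsf T}\\ m&S-\nabla_x^2\rho+\Pi\,\mathrm{Id}\end{pmatrix}.
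\]
By \eqref{laws}, the space-time divergence of $\mathbf T$ is $(q_0,q)$. Integrating by parts and using $\int_\T\Delta\rho=0$, we find
\begin{equation}\label{upper}
\begin{aligned}
\int_\T\mathbf T:H&=\frac VT\int_\T\rho+\frac1R\int_\T(\tr S+3\Pi)-\int_\T(q_0\partial_t\phi+q\cdot\nabla_x\phi)\\
&\le7\cP+V\delta R^3+\frac{C_z}R.
\end{aligned}
\end{equation}

\emph{Step 4. Lower bound.} We have $\nabla\rho\otimes\nabla\rho/\rho-\nabla_x^2\rho=-\rho\nabla_x^2\log\rho$. So \eqref{pos2} and $H>0$ give
\[
\mathbf T:H\ge\mathbf T_0:H-\rho H_{kl}\,\partial_k\partial_l\log\rho,\qquad
\mathbf T_0=\begin{pmatrix}\rho&m^{\mathsf T}\\ m&\rho^{-1}m\otimes m+\Pi\,\mathrm{Id}\end{pmatrix}.
\]
The matrix $\mathbf T_0$ is positive semidefinite, with determinant $\rho\Pi^3$. The arithmetic-geometric mean inequality yields
\begin{equation}\label{amgm}
\mathbf T_0:H\ge4(\det\mathbf T_0\,\det H)^{1/4}=4c^{1/4}\rho^{1/2}\Pi^{3/4}.
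\end{equation}

We claim that the other term has a nonnegative integral. Write $H^{-1}=(H^{\alpha\beta})$. Differentiating $\log\det H=\log\rho+\log c$ twice, and using $\partial_k\partial_lH_{\alpha\beta}=\partial_\alpha\partial_\beta H_{kl}$, we get
\[
\partial_k\partial_l\log\rho=H^{\alpha\beta}\partial_\alpha\partial_\beta H_{kl}-\Gamma_{kl},\qquad
\Gamma_{kl}=\tr\big(H^{-1}(\partial_kH)H^{-1}(\partial_lH)\big).
\]
The matrix $\Gamma$ is the Gram matrix of the symmetric matrices $H^{-1/2}(\partial_kH)H^{-1/2}$. Hence $H_{kl}\Gamma_{kl}\ge0$. Next, $c\rho H^{-1}$ is the cofactor matrix of $H$, which is locally a Hessian. Therefore $\partial_\alpha(\rho H^{\alpha\beta})=0$. One integration by parts now gives
\begin{equation}\label{quantum}
-\int_\T\rho H_{kl}\,\partial_k\partial_l\log\rho=\int_\T\rho H_{kl}\Gamma_{kl}+\int_\T\rho H^{\alpha\beta}\,\partial_\alpha H_{kl}\,\partial_\beta H_{kl}\ge0.
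\end{equation}

\emph{Step 5. Conclusion.} By \eqref{upper}, \eqref{amgm} and \eqref{quantum},
\[
4\int_\T\rho^{1/2}\Pi^{3/4}\le\Big(\frac{T(\cM+\delta R^3)}V\Big)^{1/4}\Big(7\cP+V\delta R^3+\frac{C_z}R\Big).
\]
On the fundamental domain $I\times[-R/2,R/2]^3$, the periodic functions $\rho$ and $\Pi$ dominate the mollifications of the original ones. Let $\delta\to0$ and apply Fatou's lemma. Then let $R\to\infty$. Since $V=\cP/\cM$, the proposition follows.
\end{proof}

\section{Eventual regularity and scattering}\label{sec:main}

\subsection{Reduction to the deterministic problem}
Let $g$ be admissible and let $u$ be an $H^2$ solution of \eqref{nlsg}. Decompose the data as $u(0)=v_0+w_0$ with $v_0,w_0\in H^2$, and set
\[
v=e^{it\Delta}v_0,\qquad w=u-v,\qquad \cE(t)=\|w(t)\|_{H^1}^2+\int_{\R^3}G(|u(t)|^2)\,dx.
\]
Since $i\partial_tw=-\Delta w+F(u)$ and $\bar uF(u)$ is real, we have
\begin{equation}\label{dE}
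\cE'(t)=-2\im\int_{\R^3}\bar vF(u)\,dx+2\re\int_{\R^3}\overline{F(u)}\,i\Delta v\,dx.
\end{equation}
Our standing assumption is
\begin{equation}\label{standing}
K\ge K_0,\qquad \|v\|_Y\le K^{-730},
\end{equation}
and we write
\[
\ep=K^{-2},\qquad L=K^{700}.
\]
The central result is the following.

\begin{prop}[Extinction]\label{prop:ext}
Assume \eqref{standing}. Let $T_0\ge0$ and $T_1\ge T_0+2L$. Suppose that
\[
\cE(t)\le K^2\ \text{ on }[0,T_1],\qquad \|e^{it\Delta}w_0\|_\infty\le K^{-3}\ \text{ on }[T_0,T_1].
\]
Then $\|u(t)\|_\infty\le\ep$ for all $t\in[T_0+2L,T_1]$.
\end{prop}

\begin{prop}[Almost conservation]\label{prop:cons}
Assume \eqref{standing}, $\|w_0\|_{H^4}\le K$ and $\cE(0)\le K^2/2$. Then $\cE(t)\le K^2$ for all $t\ge0$. Moreover, there is $T_*<\infty$, depending only on $w_0$ and $K$, such that $\|u(t)\|_\infty\le\ep$ for $t\ge T_*$.
\end{prop}

\begin{prop}[Passage to the limit]\label{prop:lim}
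Let $u_n$ be as in Definition \ref{def:leray}, and let $v$ be a free solution satisfying \eqref{standing}. Write $u_n=v_n+w_n$ with $v_n=P_{\le n}v$, and let $\cE_n$ be the corresponding functional. Suppose that for all large $n$ we have $v_n(0)\in H^2$ and
\[
\|v_n\|_Y\le K^{-730},\qquad \sup_{t\in\R}\cE_n(t)\le K^2,\qquad \sup_{|t|\ge T_*}\|u_n(t)\|_\infty\le\ep.
\]
Then Leray solutions exist. Each Leray solution $u$ solves \eqref{nls} in the sense of distributions, and $w=u-v\in L^\infty(\R;H^1)$. On $\{|t|\ge T_*\}$ we have $|u|\le\ep$, and $w$ is continuous in $H^1$. Finally, $e^{-it\Delta}w(t)$ converges in $H^1$ as $t\to\pm\infty$.
\end{prop}

The symmetry $u(t)\mapsto\overline{u(-t)}$ gives the analogues of Propositions \ref{prop:ext} and \ref{prop:cons} for negative times. The three propositions are proved in Sections \ref{sec:amp}--\ref{sec:lim}. We first deduce the main results from them.

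\begin{proof}[Proof of Theorem \ref{thm:det}]
Choose $K$ and $T_0$ as in the statement, and take $v=0$. By \eqref{dE}, $\cE_n$ is constant. The operators $P_{\le n}$ are uniformly bounded on every $L^q$. So \eqref{gG} gives $\cE_n\lesssim K$, and $\|e^{it\Delta}P_{\le n}u_0\|_\infty\lesssim K^{-4}$ for $|t|\ge T_0$. For $K_0$ large, Proposition \ref{prop:ext} applies to $u_n$ with any $T_1\ge T_0+2L$. Hence $\|u_n(t)\|_\infty\le\ep$ for $|t|\ge T_0+2L$, and Proposition \ref{prop:lim} gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:late}]
Let $[0,T_{\max})$ be the maximal forward interval of existence, and let $3L\le T_1<T_{\max}$. On $[0,T_1]$ the solution is bounded, so it solves \eqref{nlsg} with $g=g_n$ for some $n$. By Lemma \ref{lem:str}, $\|e^{it\Delta}u_0\|_\infty\le K^{-3}$ for $t\ge K^3$. Proposition \ref{prop:ext} with $v=0$ and $T_0=K^3$ gives $\|u(T_1)\|_\infty\le\ep$.

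Thus $u$ is bounded on $[0,T_{\max})\times\R^3$. Since $\||u|^pu\|_{H^2}\lesssim\|u\|_\infty^p\|u\|_{H^2}$, Gronwall's inequality shows that $T_{\max}=\infty$. The solution is then a Leray solution for $t\ge0$, and it scatters by Theorem \ref{thm:det}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:as}]
If $s\ge1$, then almost surely $f^\omega$ satisfies the hypotheses of Theorem \ref{thm:det}, by Lemma \ref{lem:prob}(2). This proves the theorem in that case.

Suppose now that $a\ge a_0(1+|s|)$, with $a_0=5\cdot10^4$. Fix $\omega$ such that $f^\omega\in H^s$ and Lemma \ref{lem:prob}(1) holds. For a dyadic number $N_0$, set
\[
w_0=P_{\le N_0}f^\omega,\qquad v=e^{it\Delta}P_{>N_0}f^\omega,\qquad K=K_1(1+\|w_0\|_{H^4})^4,
\]
where $K_1\ge K_0$ is a large absolute constant. Then
\[
K\le C(\omega)N_0^{16+4|s|},\qquad \|v\|_Y+\sup_n\|P_{\le n}v\|_Y\le C(\omega)N_0^{4+|s|-a/4}.
\]
Since $a/4>4+|s|+730(16+4|s|)$, we can fix $N_0$ so large that the second quantity is at most $K^{-730}$.

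For $n\ge2N_0$ we have $u_n(0)=v_n(0)+w_0$. By \eqref{gG} and the Sobolev embedding, $\cE_n(0)\lesssim(1+\|w_0\|_{H^4})^8$. Hence $\cE_n(0)\le K^2/2$ if $K_1$ is large. Proposition \ref{prop:cons} applies in both time directions, with $T_*$ independent of $n$. We conclude by Proposition \ref{prop:lim}, noting that $u-e^{it\Delta}f^\omega=w-e^{it\Delta}w_0$.
\end{proof}

\subsection{Small and large amplitudes}\label{sec:amp}
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[4,\infty)$. Define
\[
g^\sharp(\rho)=\chi(\rho/\ep^2)g(\rho),\qquad F^\sharp=g^\sharp(|u|^2)u,\qquad F^\flat=F(u)-F^\sharp.
\]
For $0\le\sigma\le t$, set
\[
A(t)=\|F^\sharp(t)\|_1,\qquad \cR(\sigma,t)=\int_0^\sigma(t-s)^{-3/2}A(s)\,ds,
\]
and
\[
B_\sigma(t)=e^{it\Delta}w_0-i\int_0^te^{i(t-s)\Delta}F^\flat(s)\,ds-i\int_0^\sigma e^{i(t-s)\Delta}F^\sharp(s)\,ds.
\]
The function $\cR(\sigma,t)$ is nonincreasing in $t$. For $t\ge\sigma$ we have
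\begin{equation}\label{wB}
(i\partial_t+\Delta)B_\sigma=F^\flat,\qquad w(t)=B_\sigma(t)-i\int_\sigma^te^{i(t-s)\Delta}F^\sharp(s)\,ds.
\end{equation}

\begin{lem}\label{lem:amp}
Assume \eqref{standing} and $\cE\le K^2$ on $[0,T_1]$. Then for $0\le\sigma\le t\le T_1$,
\begin{gather}
\|F^\flat(t)\|_{W^{1,1}\cap H^1}\lesssim K^{-4},\qquad A(t)+\|F(u(t))\|_1\lesssim K^4,\label{Fbounds}\\
\|B_\sigma(t)\|_\infty\lesssim\|e^{it\Delta}w_0\|_\infty+K^{-4}+\cR(\sigma,t).\label{Bbound}
\end{gather}
\end{lem}

\begin{proof}
Let $\theta=\min(|u|,2\ep)^4$. Since $p\ge4$,
\[
|F^\flat|\lesssim\ep\theta,\qquad |\nabla F^\flat|\lesssim\theta\,(|\nabla w|+|\nabla v|).
\]
We have $\|\theta\|_1\lesssim\|v\|_4^4+\ep^2\|w\|_2^2\lesssim K^{-2}$ and $\|\theta\|_\infty\lesssim K^{-8}$. Hence $\|\theta\|_2\lesssim K^{-5}$. The bound on $F^\flat$ now follows from H\"older's inequality, $\|\nabla w\|_2\le K$ and $\|\nabla v\|_\infty\le K^{-730}$.

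By \eqref{gG}, $A\le\ep^{-1}\int|u|^2g(|u|^2)\le4K^4$. This proves \eqref{Fbounds}.

By Lemma \ref{lem:str} and the embedding $W^{1,4}(\R^3)\subset L^\infty$,
\[
\|e^{i\tau\Delta}F^\flat(s)\|_\infty\lesssim\min(\tau^{-3/4},\tau^{-3/2})\,\|F^\flat(s)\|_{L^1\cap W^{1,4/3}}.
\]
The kernel is integrable on $(0,\infty)$, so the second term of $B_\sigma$ is $O(K^{-4})$ in $L^\infty$. The third term is at most $\cR(\sigma,t)$ by Lemma \ref{lem:str}.
\end{proof}

We also need the standard theory at small amplitude. For an interval $J$, set
\[
\|w\|_{X(J)}=\|w\|_{L^{10/3}_t(J;W^{1,10/3})}+\|w\|_{L^4_{t,x}(J\times\R^3)}.
\]

\begin{lem}\label{lem:small}
Assume \eqref{standing}. Let $J$ be a closed interval with left endpoint $t_0$. If $|u|\le\ep$ on $J\times\R^3$ and $\|w(t_0)\|_{H^1}\le K$, then
\[
\|w\|_{X(J)}\lesssim K,\qquad \|F(u)\|_{L^{4/3}_{t,x}(J\times\R^3)}\lesssim1.
\]
\end{lem}

\begin{proof}
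On $J$ we have $|F(u)|\le|u|^5$ and $|\nabla F(u)|\lesssim|u|^4|\nabla u|$. With all norms taken over $J\times\R^3$, H\"older's inequality gives
\begin{align*}
\|F(u)\|_{L^{10/7}}&\le\ep^{11/5}\|u\|_{L^4}^{14/5},\\
\|\nabla F(u)\|_{L^{10/7}}&\lesssim\ep^{12/5}\|u\|_{L^4}^{8/5}\|\nabla w\|_{L^{10/3}}+\ep^{11/5}\|u\|_{L^4}^{9/5}\|\nabla v\|_{L^4}.
\end{align*}
Therefore
\begin{equation}\label{nonlin}
\|F(u)\|_{L^{10/7}_tW^{1,10/7}_x}\lesssim K^{-4}(1+\|w\|_{X(J)})^3.
\end{equation}
We apply Lemma \ref{lem:str} with $(q,r)=(\frac{10}3,\frac{10}3)$ and $(4,3)$, and use $W^{1,3}\subset L^4$. This gives
\[
\|w\|_{X(J)}\lesssim K+K^{-4}(1+\|w\|_{X(J)})^3.
\]
The same holds on every subinterval with left endpoint $t_0$. A continuity argument yields $\|w\|_{X(J)}\lesssim K$. Finally, $\|F(u)\|_{L^{4/3}}\le\ep^2\|u\|_{L^4}^3\lesssim1$.
\end{proof}

\subsection{Modified Morawetz estimate}
We now apply Proposition \ref{prop:mor} to the difference between $u$ and a small background $b$. As in the interaction Morawetz estimate of \cite{SSW}, we use the structure of the nonlinearity to move a derivative onto the background.

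\begin{lem}\label{lem:modmor}
Let $\tilde F$ be either $F(u)$ or $F^\sharp$. On a compact interval $I$, suppose that $u=b+z$, where $|b|\le\ep/4$, $\nabla b$ is bounded, and $z\in C(I;H^2)\cap C^1(I;L^2)$ solves
\[
(i\partial_t+\Delta)z=\tilde F+e,\qquad e\in C(I;H^1).
\]
Then
\begin{equation}\label{mass}
\Big|\frac d{dt}\|z\|_2^2\Big|\le2\|b\|_\infty\|\tilde F\|_1+2\|z\|_2\|e\|_2.
\end{equation}
Moreover, if $\cM,\cP>0$ satisfy
\begin{align*}
\cM&\ge\sup_I\|z\|_2^2+\int_I\big(\|b\|_\infty\|\tilde F\|_1+\|z\|_2\|e\|_2\big)\,dt,\\
\cP&\ge\sup_I\|z\|_2\|\nabla z\|_2+\int_I\big(\|\nabla b\|_\infty\|\tilde F\|_1+\|b\|_\infty\|\nabla(\tilde F-F^\sharp)\|_1\big)\,dt\\
&\qquad+\int_I\big(\|e\|_2\|\nabla z\|_2+\|z\|_2\|\nabla e\|_2\big)\,dt,
\end{align*}
then
\begin{equation}\label{modmor}
\int_IA(t)\,dt\lesssim K|I|^{1/4}\cM^{1/2}\cP^{3/4}.
\end{equation}
\end{lem}

\begin{proof}
If $(i\partial_t+\Delta)z=\mathcal N$, a direct computation gives
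\begin{align*}
\partial_t\rho+\partial_km_k&=2\im(\bar z\mathcal N),\\
\partial_tm_k+\partial_l(S_{kl}-\partial_k\partial_l\rho)&=2\re(\overline{\mathcal N}\partial_kz-\bar z\partial_k\mathcal N)\\
&=4\re(\overline{\mathcal N}\partial_kz)-2\partial_k\re(\bar z\mathcal N).
\end{align*}
Write $\tilde F=\tilde g(|u|^2)u$, and let $\tilde G$ be the primitive of $\tilde g$ vanishing at $0$. Since $z=u-b$, we have
\begin{align*}
4\re(\overline{\tilde F}\nabla z)&=2\nabla\big(\tilde G(|u|^2)\big)-4\re(\overline{\tilde F}\nabla b),\\
\bar z\tilde F&=|u|^2\tilde g(|u|^2)-\bar b\tilde F.
\end{align*}
Hence \eqref{laws} holds with
\begin{align*}
\Pi&=2|u|^2\tilde g(|u|^2)-2\tilde G(|u|^2)-2\re(\bar bF^\sharp),\\
q_0&=-2\im(\bar b\tilde F)+2\im(\bar ze),\\
q&=-4\re(\overline{\tilde F}\nabla b)+2\nabla\re\big(\bar b(\tilde F-F^\sharp)\big)+2\re(\bar e\nabla z-\bar z\nabla e).
\end{align*}
The formula for $q_0$ gives \eqref{mass}. Since $|\tilde F-F^\sharp|\le|\tilde F|$, the bounds required in Proposition \ref{prop:mor} hold with constant multiples of $\cM$ and $\cP$.

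It remains to bound $\Pi$ from below. The function $\tilde g(r)/r$ is nondecreasing, so $2\tilde G(r)\le r\tilde g(r)$. Where $F^\sharp\ne0$ we have $|u|\ge\ep\ge4|b|$, and thus $|z|\ge\frac34|u|$. Therefore, everywhere,
\[
\Pi\ge|u|^2\tilde g(|u|^2)-2|b||u|g^\sharp(|u|^2)\ge\tfrac12|u|^2g^\sharp(|u|^2)\ge0.
\]
Where $F^\sharp\ne0$, the bound $g^\sharp(|u|^2)\le|u|^p$ and the assumption $4\le p\le6$ give
\begin{equation}\label{p6}
|z|\,\Pi^{3/4}\gtrsim|u|^{5/2}g^\sharp(|u|^2)^{3/4}\ge|u|^{\frac{6-p}4}|F^\sharp|\ge\ep^{1/2}|F^\sharp|.
\end{equation}
Since $\ep^{1/2}=K^{-1}$, Proposition \ref{prop:mor} yields \eqref{modmor}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ext}}
We work under the hypotheses of the proposition. For $N\ge K^{200}$, set
\[
\tau_N=N^{-11/10},\qquad h_N=N^{-17/10}.
\]
Call a pair of times $T_0\le\sigma\le t_0\le T_0+L+1$ \emph{$N$-quiet} if
\begin{equation}\label{quiet}
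\int_\sigma^{t_0}A(s)\,ds\le N^{-5/2},\qquad \cR(\sigma,t_0)\le K^{-3}.
\end{equation}

\begin{lem}\label{lem:key}
If $N\ge K^{200}$ and $(\sigma,t_0)$ is $N$-quiet, then
\[
\int_{t_0}^{t_0+\tau_N}A(t)\,dt\le N^{-2}.
\]
\end{lem}

\begin{proof}
On $[t_0,t_0+\tau_N]\subset[T_0,T_1]$, define
\[
b=v+P_{\le N}B_\sigma,\qquad z=u-b=w-P_{\le N}B_\sigma.
\]
By \eqref{Bbound} and \eqref{quiet}, $\|B_\sigma(t)\|_\infty\lesssim K^{-3}$. Hence $\|b\|_\infty\le\ep/4$ for $K_0$ large, and $\|\nabla b\|_\infty\lesssim N$. By \eqref{wB},
\[
(i\partial_t+\Delta)z=F^\sharp+e,\qquad e=P_{>N}F^\flat.
\]
By \eqref{Fbounds}, $\|e\|_2\lesssim N^{-1}$ and $\|\nabla e\|_2\lesssim1$. At the initial time, \eqref{wB} gives
\[
z(t_0)=P_{>N}w(t_0)-iP_{\le N}\int_\sigma^{t_0}e^{i(t_0-s)\Delta}F^\sharp(s)\,ds.
\]
Bernstein's inequality and \eqref{quiet} then yield
\[
\|z(t_0)\|_2\lesssim KN^{-1}+N^{3/2}\int_\sigma^{t_0}A\,ds\lesssim KN^{-1}.
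\]

We argue by continuity. Let $I=[t_0,t_1]$ with $t_1\le t_0+\tau_N$, and assume that $\int_IA\,dt\le N^{-2}$. By \eqref{mass},
\[
\sup_I\|z\|_2^2\lesssim K^2N^{-2}+N^{-2}+N^{-1}\sup_I\|z\|_2,
\]
so $\|z\|_2\lesssim KN^{-1}$ on $I$. The Fourier transforms of $z$ and $w$ agree for $|\xi|\ge2N$. Therefore, on $I$,
\[
\|\nabla z\|_2\lesssim\|\nabla w\|_2+N\|z\|_2\lesssim K.
\]
We also have $\int_I\|\nabla b\|_\infty A\,dt\lesssim N^{-1}$. So Lemma \ref{lem:modmor} applies with $\tilde F=F^\sharp$ and
\[
\cM=CK^2N^{-2},\qquad \cP=CK^2N^{-1}.
\]
It gives
\[
\int_IA\,dt\lesssim K^{7/2}\tau_N^{1/4}N^{-7/4}=K^{7/2}N^{-2-\frac1{40}}\le K^{-3/2}N^{-2}.
\]
For $K_0$ large this implies $\int_IA\,dt\le\frac12N^{-2}$, which closes the continuity argument.
\end{proof}

We shall select times by averaging. For $h>0$, let $k_h(\tau)=\min(h^{-3/2},\tau^{-3/2})$, so that $\int_0^\infty k_h=3h^{-1/2}$. By Fubini's theorem, for any interval $[t_0,t_0+\ell]$ there is $t'\in[t_0+\ell/2,t_0+\ell]$ such that
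\begin{equation}\label{avg}
\int_{t_0}^{t'}k_h(t'-s)A(s)\,ds\le\frac6{\ell h^{1/2}}\int_{t_0}^{t_0+\ell}A(s)\,ds.
\end{equation}

\smallskip
\emph{Step 1. The first quiet pair.} Apply Lemma \ref{lem:modmor} on $I=[T_0,T_0+L]$ with $b=v$, $z=w$, $\tilde F=F(u)$ and $e=0$. By \eqref{Fbounds}, the time integrals in $\cM$ and $\cP$ are $O(LK^4\|v\|_Y)=O(1)$. So we may take $\cM=\cP=CK^2$, and we obtain
\[
\int_IA\,dt\lesssim K^{7/2}L^{1/4}.
\]
By \eqref{avg} with $h=1$, there is $t_0\in[T_0+L/2,T_0+L]$ such that
\[
\int_{T_0}^{t_0}k_1(t_0-s)A(s)\,ds\lesssim K^{7/2}L^{-3/4}\le K^{-521}.
\]
Set $\sigma_0=t_0-1$ and $N_j=2^jK^{200}$. Then $\int_{\sigma_0}^{t_0}A\,ds\le K^{-500}=N_0^{-5/2}$. Using $A\lesssim K^4$ on $[0,T_0]$, we also get
\[
\cR(\sigma_0,t_0)\lesssim K^4L^{-1/2}+K^{-521}.
\]
Thus $(\sigma_0,t_0)$ is $N_0$-quiet, and $\cR(\sigma_0,t_0)\le\frac12K^{-3}$.

\smallskip
\emph{Step 2. Iteration.} We construct $N_j$-quiet pairs $(\sigma_j,t_j)$ such that
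\begin{equation}\label{iter}
t_j\le\sigma_{j+1}\le t_{j+1}\le t_j+\tau_{N_j},\qquad
\cR(\sigma_{j+1},t_{j+1})\le\cR(\sigma_j,t_j)+7N_j^{-1/20}.
\end{equation}
For $K_0$ large, $\sum_j\tau_{N_j}\le1$ and $\sum_j7N_j^{-1/20}\le\frac12K^{-3}$. So \eqref{iter} guarantees that $t_{j+1}\le T_0+L+1$ and $\cR(\sigma_{j+1},t_{j+1})\le K^{-3}$ at every stage.

Suppose that $(\sigma_j,t_j)$ has been constructed, and write $N=N_j$ and $h=h_N$. By Lemma \ref{lem:key} and \eqref{avg}, there is $t_{j+1}\in[t_j+\tau_N/2,t_j+\tau_N]$ with
\begin{equation}\label{choice}
\int_{t_j}^{t_{j+1}}k_h(t_{j+1}-s)A(s)\,ds\le6N^{\frac{11}{10}+\frac{17}{20}-2}=6N^{-1/20}.
\end{equation}
Set $\sigma_{j+1}=t_{j+1}-h$. Since $h\le\tau_N/2$, we have $\sigma_{j+1}\ge t_j$. By \eqref{choice},
\[
\int_{\sigma_{j+1}}^{t_{j+1}}A\,ds\le6h^{3/2}N^{-1/20}=6N^{-13/5}\le(2N)^{-5/2}.
\]
Next, split the integral defining $\cR(\sigma_{j+1},t_{j+1})$ at $\sigma_j$ and $t_j$. The monotonicity of $\cR$, \eqref{quiet} and \eqref{choice} bound the three pieces, giving
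\[
\cR(\sigma_{j+1},t_{j+1})\le\cR(\sigma_j,t_j)+(\tau_N/2)^{-3/2}N^{-5/2}+6N^{-1/20}.
\]
The middle term is $O(N^{-17/20})$. This proves \eqref{iter}, and $(\sigma_{j+1},t_{j+1})$ is $N_{j+1}$-quiet.

\smallskip
\emph{Step 3. Conclusion.} By \eqref{iter}, $\sigma_j$ and $t_j$ increase to a common limit $t_\infty\le T_0+L+1$. Since $\cR(\sigma_j,t_\infty)\le K^{-3}$ for all $j$, monotone convergence gives $\cR(t_\infty,t_\infty)\le K^{-3}$. By \eqref{Bbound}, for $K_0$ large,
\[
\|v(t)+B_{t_\infty}(t)\|_\infty\le\ep/2\qquad\text{for }t\in[t_\infty,T_1].
\]
In particular $\|u(t_\infty)\|_\infty\le\ep/2$, by \eqref{wB}.

If $|u|\le\ep$ on $[t_\infty,t]\times\R^3$ with $t\le T_1$, then $F^\sharp$ vanishes there. In that case \eqref{wB} gives $u(t)=v(t)+B_{t_\infty}(t)$, so $\|u(t)\|_\infty\le\ep/2$. Since $u\in C(\R;H^2)\subset C(\R;L^\infty)$, a continuity argument shows that $\|u(t)\|_\infty\le\ep/2$ on all of $[t_\infty,T_1]$. This proves Proposition \ref{prop:ext}. \qed

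\subsection{Almost conservation law}
\begin{proof}[Proof of Proposition \ref{prop:cons}]
Let $y=e^{it\Delta}w_0$. We use the Sobolev embedding in $t$ and $x$, the equation $\partial_ty=i\Delta y$, and Lemma \ref{lem:str}. They give
\[
\sum_{k\ge0}\ \sup_{t\in[k,k+1]}\|y(t)\|_\infty^4\lesssim\|y\|_{L^4_tW^{3,4}_x}^4\lesssim\|w_0\|_{H^4}^4\le K^4.
\]
Call an integer $k\ge0$ \emph{bad} if $\sup_{[k,k+1]}\|y(t)\|_\infty>K^{-3}$. There are $O(K^{16})$ bad integers. Set
\[
\mathcal B=[0,3L]\cup\bigcup_{k\text{ bad}}[k,k+3L].
\]
This is a bounded set of measure $O(K^{716})$, which depends only on $w_0$ and $K$. Its complement in $[0,\infty)$ consists of $O(K^{16})$ intervals. If $t\ge0$ and $t\notin\mathcal B$, then $\|y\|_\infty\le K^{-3}$ on $[t-2L,t]$.

Suppose that $\cE\le K^2$ on $[0,T]$. For $t\in[0,T]\setminus\mathcal B$, Proposition \ref{prop:ext} with $T_0=t-2L$ and $T_1=t$ gives $\|u(t)\|_\infty\le\ep$. By \eqref{dE} and Lemma \ref{lem:small}, each component $J$ of $[0,T]\setminus\mathcal B$ satisfies
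\[
\int_J|\cE'|\,dt\lesssim\|F(u)\|_{L^{4/3}_{t,x}(J\times\R^3)}\|v\|_Y\lesssim\|v\|_Y.
\]
On $\mathcal B\cap[0,T]$, \eqref{dE} and \eqref{Fbounds} give $|\cE'|\lesssim K^4\|v\|_Y$. Altogether,
\[
\int_0^T|\cE'|\,dt\lesssim(K^{16}+K^{720})\|v\|_Y\lesssim K^{-10}.
\]
Hence $\cE\le\frac34K^2$ on $[0,T]$. By continuity, $\cE\le K^2$ on $[0,\infty)$. The second assertion then holds with $T_*=\sup\mathcal B$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lim}}\label{sec:lim}
Write $F_n(u)=g_n(|u|^2)u$. Since $\nabla v$ is bounded, $v_n\to v$ uniformly. The sequence $w_n$ is bounded in $L^\infty(\R;H^1)$. By \eqref{Fbounds} and its analogue for negative times, $\partial_tw_n$ is bounded in $L^\infty(\R;H^{-1}+L^1)$. By the Rellich and Arzel\`a--Ascoli theorems, $(u_n)$ is precompact in $C_{\rm loc}(\R;L^2_{\rm loc})$. So Leray solutions exist.

Let $u$ be one of them, and let $w=u-v$. Then $w\in L^\infty(\R;H^1)$ is weakly continuous in $H^1$, and $u(0)=u_0$. Along a subsequence, $u_n\to u$ almost everywhere, and hence $F_n(u_n)\to|u|^pu$ almost everywhere. By \eqref{gG}, $|F_n(u_n)|\le|u_n|^{p+1}$, and for every $\Lambda>0$,
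\[
\int_{\{|u_n(t)|>\Lambda\}}|F_n(u_n(t))|\,dx\le\frac{4K^2}\Lambda.
\]
Thus $F_n(u_n)$ is locally equi-integrable, and it converges to $|u|^pu$ in $L^1_{\rm loc}$. Therefore $u$ solves \eqref{nls} in the sense of distributions.

On $J=[T_*,\infty)$ we have $|u|\le\ep$. Lemma \ref{lem:small} gives $\|w_n\|_{X(J)}\lesssim K$, so $\|w\|_{X(J)}\lesssim K$ by weak lower semicontinuity. The estimate \eqref{nonlin} then shows that $|u|^pu\in L^{10/7}(J;W^{1,10/7})$. By uniqueness for the linear equation,
\[
e^{-it\Delta}w(t)=e^{-iT_*\Delta}w(T_*)-i\int_{T_*}^te^{-is\Delta}(|u|^pu)(s)\,ds,\qquad t\in J.
\]
By Lemma \ref{lem:str}, the right side is continuous in $H^1$ and converges in $H^1$ as $t\to+\infty$. The argument for $t\le-T_*$ is the same. \qed

\end{document}
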